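# Algebraic classes of bounded norm on abelian schemes in characteristic $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal A\to S$ be a principally polarized abelian scheme over a variety over $\overline{\mathbb F}_p$. We prove that the integral algebraic classes of bounded norm on its closed fibres are the values of finitely many Tate classes, defined on finite covers of closed subvarieties of $S$. This is a counterpart in characteristic $p$ of the finiteness theorem of Cattani, Deligne and Kaplan. It holds for every $p$, every codimension and every Newton polygon. We deduce it from a closed embedding theorem for the loci in Siegel modular varieties cut out by arbitrary algebraic tensors, which need not come from a Shimura datum.

## 1. Introduction

### 1.1. Main results and outline

Let $A$ be a principally polarized abelian variety over $\mathbb F=\overline{\mathbb F}_p$. An *algebraic class* on $A$ is a cycle with rational coefficients, modulo numerical equivalence. A class of codimension $r$ is *integral* if its realizations lie in $H^{2r}_{\text{ét}}(A,\widehat{\mathbb Z}^p(r))$ and $H^{2r}_{\rm cris}(A/W(\mathbb F))$. The polarization induces a pairing $Q$ on $H^{2r}(r)=(\wedge^{2r}H^1)(r)$, which is rational and positive definite on algebraic classes (see 2.1.1).

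Over $\mathbb C$, the integral Hodge classes of bounded norm in a family form finitely many algebraic families [CDK]. Our main theorem is the corresponding statement over $\mathbb F$.

**Theorem 1.1.1.** *Let $a:\mathcal A\to S$ be a principally polarized abelian scheme, with $S$ of finite type over $\mathbb F$, and let $r,N\ge0$. There are finitely many finite morphisms $Z_j\to S$, with $Z_j$ normal and connected, and sections*
$$\xi_j\in H^0\big(Z_j,\,R^{2r}a_*\widehat{\mathbb Z}^p(r)\big)$$
*with the following property. For every $s\in S(\mathbb F)$, every integral algebraic class $\xi$ of codimension $r$ on $\mathcal A_s$ with $Q(\xi,\xi)\le N$ is the value of some $\xi_j$ at a point above $s$.*

We may assume that each $\xi_j$ has an algebraic value. It is then a Tate class on the generic fibre and on every closed fibre. If $Z_j\to S$ is dominant, the values of $\xi_j$ have finite monodromy orbits. This gives the following.

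**Corollary 1.1.2.** *Let $S$ be normal and connected. The points $s\in S(\mathbb F)$ at which $\mathcal A_s$ has an integral algebraic class with $Q(\xi,\xi)\le N$ and infinite monodromy orbit are not Zariski dense. If $S$ is a curve, they are finite in number.*

For divisors these statements are classical, because homomorphisms of bounded Rosati norm form a scheme of finite type. In higher codimension, the norm of a class is not known to bound the degree of a cycle representing it, so Hilbert schemes do not apply.

One case is well understood: tensors that are reductions of the Hodge cycles defining a Shimura variety of Hodge type. They live on the integral models of [Ki10], whose points are studied in [Ki17]. Xu [Xu] shows that at hyperspecial level these models embed in Siegel models. We deduce Theorem 1.1.1 from an embedding theorem in characteristic $p$ in which the group $L$ fixing the tensors is an arbitrary connected reductive group. The notation is explained in §2.

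**Theorem 1.1.3.** *Let $x_0=(A_0,\psi_0,\xi_0)$ be a datum as in 2.1.3, with group $L$. Consider the points of the prime-to-$p$ Siegel tower that carry algebraic tensors whose étale realization is matched with $\xi_0$ by the level structure, and whose polarized Dieudonné module with tensors is isomorphic to that of $x_0$. Let $\mathscr S_L$ be their Zariski closure. For every sufficiently small compact open $\mathcal K\subset L(\mathbb A^p)$ there is a level $K'\supset\mathcal K$ and a closed embedding*
$$\mathscr S_L/\mathcal K\hookrightarrow\mathcal M_{K'}$$
*into the Siegel modular variety of level $K'$.*

The closest earlier work in characteristic $p$ concerns Chai's Tate-linear subvarieties and mod $p$ forms of the Mumford–Tate conjecture; see Jiang [Ji] and Jiang–Shankar [JS]. Our proof depends on two recent preprints [OA1, OA2], surveyed in [Mi26]. They prove the Hodge conjecture for CM abelian varieties and the algebraicity of specialized Hodge classes. In particular they settle the rationality conjecture of Deligne recalled in [Xu].

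Theorem 1.1.1 is weaker than [CDK] in one respect. Every value of $\xi_j$ is algebraic with $\mathbb Q_\ell$-coefficients, but we do not prove that every value has rational coefficients. Thus we describe the Zariski closure of the locus of classes of bounded norm, and do not claim that this locus is closed.

The proof has three steps.

1. After tensoring with a totally real field $F$, each root of $L$ gives an algebraic family through a given point, along which the tensors persist. It is built from Frobenius twists of the universal family over a unitary Shimura variety.
2. A chain of these families leads to a point with finite Hecke orbit. Counting sections back along the chain shows that the closure of each Hecke orbit has monodromy in $L$.
3. The same families show that two points with the same local invariants have the same orbit closure over some $F$. This field depends on the points. We choose it split at $p$ over a fixed field $F_0$, and descend to $F_0$ by means of Rapoport–Zink spaces.

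Several ideas are borrowed. The use of rank one subvarieties and of stabilizers follows Chai [Ch95], and degeneration through Ekedahl–Oort strata follows Oort [Oo]. Twisting by CM Hodge structures is from Deligne [De79]. Changes of signature in characteristic $p$, and restriction of scalars, appear in [XZ] and [vHS]. Lemma 2.3.6 adapts arguments of Nori [No] and Bost [Bo]. The curve case of Lemma 2.3.4 is a form of Krishnamoorthy's uniqueness of clumps [Kr].

### 1.2. Organization

Section 2 sets up the moduli spaces and proves general lemmas on Hecke-stable subvarieties. The three steps above occupy §3.1, §3.2 and §3.3, and prove Theorem 1.1.3. We deduce Theorem 1.1.1 in §3.4.

## 2. Hecke orbits in Siegel modular varieties

### 2.1. Setup and notations

**2.1.1.** Let $\mathrm{Mot}$ be the category of numerical motives over $\mathbb F$ generated by abelian varieties. Write $h(A)$ for the motive $H_1(A)$, and put $h(A)^\otimes=\bigoplus_{i\le n}h(A)^{\otimes i}$ for a fixed $n$. Slopes are normalized so that an étale $p$-divisible group has slope $0$.

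The *normalized Frobenius* of a motive of weight $-i$ is its $q$-Frobenius divided by $q^{i/2}$. We freely replace it by a power. A motive is *supersingular* if its normalized Frobenius is trivial. We use the following results.

- **(M1)** $\mathrm{Mot}$ is a semisimple Tannakian category over $\mathbb Q$, with étale and crystalline realizations. For $\ell\ne p$, $\mathrm{Hom}(M,M')\otimes\mathbb Q_\ell$ is the space of maps of $\ell$-adic realizations commuting with a power of Frobenius [OA1, Mi99].
- **(M2)** A polarization of $A$ induces a positive definite form on $\mathrm{Hom}(\mathbb Q(r),h(A)^{\otimes2r})$. This is the Hodge standard conjecture for $A^{2r}$ [OA1, Mi02].
- **(M3)** A Hodge class on an abelian variety over $\overline{\mathbb Q}$ with good reduction specializes to a single algebraic class, in all étale and crystalline realizations [OA2].

Here is a consequence of (M1). Let $M$ be a pure motive with coefficients in a number field $E$, on which Frobenius acts by an element of $E$. If $M'$ has rank one over $E$ and the same weight and slopes, then $M$ is a sum of copies of $M'$.

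**2.1.2.** We also need two facts about families.

- **(M4)** Consider abelian schemes over a normal, flat, separated scheme of finite type over the integers of a $p$-adic field. A morphism between tensor constructions on the $p$-adic Tate modules of their generic fibres induces a morphism of the corresponding $F$-isocrystals over the perfection of the special fibre. At closed points it agrees with the crystalline comparison. See [PR24, §1.1] and [KMS, §1.3].
- **(M5)** Given two abelian schemes over a normal connected $\mathbb F$-variety, a monodromy-invariant homomorphism between their fibres at a closed point extends, up to isogeny. This follows from Tate's conjecture for homomorphisms over function fields [MB].

**2.1.3.** A *datum* $x_0$ consists of a principally polarized abelian variety $(A_0,\psi_0)$ of dimension $g$, a supersingular motive $C$, and a morphism $\xi_0:C\to h(A_0)^\otimes$. We require the subgroup $L$ of the symplectic group fixing $\xi_0$ to be connected and reductive. Each realization gives a form of $L$. We fix a datum until §3.4.

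Choose a finite Galois extension $P/\mathbb Q_p$ containing all extensions of degree at most the largest order of a finite subgroup of $\mathrm{GL}_g(\mathbb Z)$. Take its residue degree $f$ so divisible that

- $(2g)!$ divides $f$;
- $f\nu^{\rm der}$ lies in the coroot lattice of $L$.

Here $\nu$ is the Newton cocharacter of $A_0$ minus the scalar $\frac12$, and $\nu^{\rm der}$ is its projection to the span of the coroots.

Fix a totally real field $F_0$ with $F_0\otimes\mathbb Q_p=P$. A field $F$ is *admissible* if it is a totally real finite extension of $F_0$ in which the prime above $p$ splits completely. In particular $F\ne\mathbb Q$.

**2.1.4.** Let $F$ be admissible or $\mathbb Q$, and let $V^pA_0$ be the rational prime-to-$p$ Tate module. Give $V^pA_0\otimes F$ the form $\mathrm{tr}_{F/\mathbb Q}(\delta\psi_0)$. Here $\delta\in F_0$ is totally positive and generates the inverse different at $p$; for $F=\mathbb Q$ take $\delta=1$.

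Let $\mathcal M=\varprojlim\mathcal M_K$ be the corresponding prime-to-$p$ Siegel tower over $\mathbb F$, with symplectic level structures. Levels $K$ are always neat. Write $\mathcal M_K^*$ for the minimal compactification and $\omega$ for its ample Hodge bundle [FC].

Let $M_F\subset\mathcal M$ be the closed subscheme on which the $\mathcal O_{F,(p)}$-action given by the level structure comes from an action on the abelian scheme, up to prime-to-$p$ isogeny. It is stable under
$$\mathcal L_F=L(\mathbb A^p\otimes F).$$
For $F\subset F'$, tensoring with $\mathcal O_{F'}$ gives an equivariant map $M_F\to M_{F'}$, written $y\mapsto y_{F'}$. For $y\in M_F(\mathbb F)$, let $Y_y$ be the Zariski closure of $y\mathcal L_F$.

**2.1.5.** Put $\mathcal K=K\cap\mathcal L_F$. Then $\mathcal M/\mathcal K$ is the limit of the $\mathcal M_{K'}$ with $\mathcal K\subset K'\subset K$. A closed $\mathcal L_F$-stable set $Y\subset M_F$ is *small* if $Y/\mathcal K\to\mathcal M_K$ is finite.

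If $Y$ is small, then $Y/\mathcal K\to\mathcal M_{K'}$ is a closed embedding for some $K'$. Indeed these maps are finite and unramified, and the complements of the diagonal in their fibre squares form a decreasing family of closed sets with empty intersection. The same argument applies to any closed subset of $\mathcal M/\mathcal K$ that is finite over $\mathcal M_K$.

The preimage in $M_F$ of a small subset of $M_{F'}$ is small. For $\mathcal L_{F'}$ meets the symplectic group over $F$ in $\mathcal L_F$, so the map between the two pro-étale covers is injective on fibres.

### 2.2. Algebraic tensors at closed points

**2.2.1.** For $y\in M_F(\mathbb F)$, regard $h(y)=h(A_y)$ as a motive with coefficients in $F$ and an $F$-bilinear form $\psi_y$. Call $y$ *rational* if the level structure carries $\xi_0$ to the realization of a morphism $\xi_y:C\otimes F\to h(y)^\otimes$. An *isogeny of rational points* is an isomorphism of the triples $(h(y),\psi_y,\xi_y)$.

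Let $I_y$ be the $F$-group of self-isogenies of a rational point $y$. It is compact at all real places. By (M1) it is a form of the centralizer in $L$ of the normalized Frobenius $\pi_y$. Hence it is connected, reductive and of the same rank as $L$.

**2.2.2.** For rational $y$, let $\mathrm{Ig}_y\to M_F$ be the perfect Igusa variety. It classifies points of $M_F$ with an isomorphism from $A_y[p^\infty]$ to their $p$-divisible group, respecting the action and the polarization. Equivalently it classifies such data up to isogeny, with a quasi-isogeny in place of the isomorphism [CS, §4.3].

So $\mathrm{Ig}_y$ has a continuous action of $\mathcal J_y\times\mathcal L_F$, where $\mathcal J_y$ is the automorphism group of the crystalline realization of $(h(y),\psi_y,\xi_y)$. A point of $\mathrm{Ig}_y$ is *rational* if its image in $M_F$ is rational and the given isomorphism respects the crystalline tensors. We write $y$ also for the base point of $\mathrm{Ig}_y$, and $\widetilde Y_y\subset\mathrm{Ig}_y$ for the closure of its $\mathcal L_F$-orbit.

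With these definitions and 2.1.5, Theorem 1.1.3 says that the images of all rational points of $\mathrm{Ig}_{x_0}$ lie in one small subset of $M_{\mathbb Q}$.

**2.2.3.** Let $F$ be admissible and $y$ rational. Suppose a maximal torus $T\subset I_y$ splits over a quadratic CM extension $E/F$ in which all primes above $p$ split. For each prime $\mathfrak P\mid p$ of $E$ there is a $\nu_{\mathfrak P}\in X_*(T)_{\mathbb Q}$ such that the $\chi$-weight space of $h(y)\otimes_FE$ has slope $\frac12+\langle\chi,\nu_{\mathfrak P}\rangle$ at $\mathfrak P$. We have $\nu_{\overline{\mathfrak P}}=-\nu_{\mathfrak P}$, and the $\nu_{\mathfrak P}$ determine $\pi_y\in T(F)$ up to torsion.

Call $T$ a *frame* of $y$ if moreover all these slopes lie in $\frac1f\mathbb Z$ and every $f\nu_{\mathfrak P}^{\rm der}$ lies in the coroot lattice.

Any two rational points of $\mathrm{Ig}_{x_0}$ acquire frames over a common $E/F$, with $F$ as large as we like. To see this, choose maximal tori over $\mathbb Q$. They are compact over $\mathbb R$, so they split over CM fields, and the completions at $p$ of their splitting fields embed in $P$.

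### 2.3. A few lemmas on Hecke-stable subvarieties

**2.3.1.** In this subsection $F$ is admissible. A *Hecke variety* is a scheme $Z$ obtained from a non-empty small set by repeatedly passing to normalizations and to non-empty closed $\mathcal L_F$-stable subsets. It is *transitive* if $\mathcal L_F$ permutes its irreducible components transitively. A small orbit closure is transitive, since $Z/\mathcal K$ has finitely many components.

Fix $\ell_0\neq p$ at which $L$ is split. A point is *central* if its Frobenius commutes with $L(F\otimes\mathbb Q_{\ell_0})$.

A point $z$ is central if its $L(F\otimes\mathbb Q_{\ell_0})$-orbit has finite image in $\mathcal M_K$. For then the conjugates $u^{-1}\pi_zu$ are bounded. On each root subgroup they are polynomial in $u$, hence constant. So $\pi_z$ commutes with $L^{\rm der}$, and it commutes with $L$ whenever it lies in $L$. It does so at every point of a small $Y_y$ with $y$ rational: geometric monodromy on $Y_y/\mathcal K$ fixes the tensors, and each component has a rational point.

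**Lemma 2.3.2.** *Let $Z$ be a normal Hecke variety and $X$ a component of $Z/\mathcal K$. Let $X^*$ be the normalization of $\mathcal M_K^*$ in $X$. Then $X^*\smallsetminus X$ has codimension at least $2$.*

*Proof.* Choose $\ell\ne p$ split in $F$. A boundary divisor gives a nilpotent monodromy operator $(N_\lambda)\in\bigoplus_{\lambda\mid\ell}\mathrm{Lie}\,L(F_\lambda)$, well defined up to $\mathbb Q_\ell^\times$ and conjugation by $\mathcal K$. Every $N_\lambda$ is nonzero, because the rational character group of the toric part is a nonzero $F$-vector space.

The lines spanned by these operators form finitely many $\mathcal K$-orbits, hence a compact set. This set is stable under $\prod_\lambda L(F_\lambda)$, since Hecke correspondences extend to finite correspondences of minimal compactifications. By Jacobson–Morozov we can scale one $N_\lambda$ towards $0$ while fixing the others. The limit line has a zero component, a contradiction. ∎

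**Lemma 2.3.3.** *Every Hecke variety has an $\mathcal L_F$-orbit that is finite modulo $\mathcal K$.*

*Proof.* We may assume $Z$ is normal, transitive and of positive dimension. The Ekedahl–Oort strata extend to affine locally closed subschemes of $\mathcal M_K^*$ ([Box]; see also [GK]). So the complement in $X^*$ of the generic stratum is a non-empty divisor. By Lemma 2.3.2 it is the closure of its intersection with $X$. Thus the locus of non-generic Ekedahl–Oort type in $Z$ is a Hecke variety of smaller dimension, and we conclude by induction. ∎

These two proofs apply equally to the adelic points of any connected reductive $F$-subgroup of the symplectic group, in place of $\mathcal L_F$.

Consider the equivalence relation on $Z(\mathbb F)$ generated by

- lying in one $\mathcal L_F$-orbit;
- lying in the image of one connected variety $Z'\to Z$ over which the abelian scheme is isogenous to a constant one.

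Equivalent points are called *linked*. A point linked to a rational point is rational and isogenous to it.

**Lemma 2.3.4.** *Let $y$ be rational with $Y_y$ small. In a transitive Hecke variety $Z$ obtained from $Y_y$, any two central points are linked.*

*Proof.* We induct on $\dim Z$, and may assume $Z$ normal. If the abelian scheme is isogenous to a constant one on the components of $Z$, all points are linked. Assume it is not. Let $X$ be a component of $Z/\mathcal K$.

We first show that a central point $z$ cannot have the generic Newton polygon. The geometric $\ell_0$-adic monodromy of $X$ has finite image in the abelianization of $L$, by class field theory. Hence, for any isomorphism $\overline{\mathbb Q}_{\ell_0}\simeq\overline{\mathbb Q}_p$, the central part of the slope cocharacter $\nu_u$ of $\pi_u$ is the same for all closed points $u\in X$. The Newton polygon at $u$ determines
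$$\mathrm{tr}(\nu_u^2)=\mathrm{tr}\big((\nu_u^{\rm cent})^2\big)+\mathrm{tr}\big((\nu_u^{\rm der})^2\big).$$
If $u$ has the same polygon as $z$, then $\nu_u^{\rm der}=0$ for every such isomorphism. The eigenvalues of $\mathrm{Ad}\,\pi_u$ are then units of absolute value $1$ everywhere, so they are roots of unity. If this held on an open set, the geometric monodromy would be finite by Chebotarev. By (M5) this contradicts our assumption.

So the central points lie in the locus $D\subset Z$ where the Newton polygon or the Ekedahl–Oort type is not generic. It is a stable divisor, by purity [dJO] and the proof of Lemma 2.3.3.

Suppose $\dim Z=1$. Then $Z/\mathcal K$ is complete by Lemma 2.3.2. Let $D_1\neq D_2$ be two orbits of central points. By transitivity, the ratio of their degrees is the same on all components of $Z/\mathcal K$. Since Jacobians over $\mathbb F$ have only torsion points, there is a function $\phi$ with divisor $n_1D_1-n_2D_2$, where $n_1,n_2>0$.

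For $h\in\mathcal L_F$, the function $h^*\phi/\phi$ is locally constant, hence of finite order. As $L(F\otimes\mathbb Q_{\ell_0})$ is compactly generated, it fixes a power of $\phi$. Its orbits are then finite modulo $\mathcal K$, so all points are central. This is a contradiction.

Suppose $\dim Z\ge2$. We claim that the image $D_X$ of $D$ in $X$ is connected. By Lemma 2.3.2, applied to the normalization of $D$, the closure of $D_X$ meets the boundary in codimension at least $3$ in $X^*$. A general complete intersection surface in $X^*$ is therefore irreducible, and meets each component of $D_X$ in a non-empty union of complete curves. On this surface the Ekedahl–Oort divisor has affine complement. So it is connected and meets every complete curve, which proves the claim.

After a translation, our two central points both map to $D_X$. Each component of $D_X$ generates a transitive Hecke variety of smaller dimension. If two of these meet, their intersection contains a central point by Lemma 2.3.3. The result follows by induction. ∎

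**2.3.5.** Let $\Gamma$ be a smooth connected curve with a marked point and a morphism to $M_F/\mathcal K$. Each $h\in\mathcal L_F$ gives a finite étale cover of $\Gamma$, of level $\mathcal K\cap h\mathcal Kh^{-1}$, which maps to $M_F/\mathcal K$ through $h$. We call its components *translates* of $\Gamma$, and mark all their points above the marked point.

Let $c$ be the degree of $\omega$ on the completion of $\Gamma$. Prime-to-$p$ isogenies preserve $\omega$. So on each translate, the degree of $\omega$ is $c$ times the number of marked points. Hence:

$(*)$ *A section of $\omega^n$ on $\mathcal M_{K'}^*$ that vanishes to order $>cn$ at all marked points of a translate vanishes on that translate.*

**Lemma 2.3.6.** *Suppose the marked point of $\Gamma$ maps into $Y'/\mathcal K$, with $Y'$ small. Then the closure of the union of the translates of $\Gamma$ is finite over $\mathcal M_K$.*

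*Proof.* We prove this for any family of translates whose marked points lie in a closed set $R\subset\mathcal M/\mathcal K$ finite over $\mathcal M_K$. Let $X_{K'}$ be the closure of the family in $\mathcal M_{K'}$. We induct on $m=\dim X_K$.

Shrink $K$, keeping $\mathcal K$, so that $R$ embeds in $\mathcal M_K$. A translate whose image in $\mathcal M_K$ lies in $R$ itself lies in $R$, by uniqueness of lifts. Discard such translates. Then no component of $X_K$ lies in $R$. We claim that
$$\dim\mathrm{Im}\big(H^0(\mathcal M^*_{K'},\omega^n)\to H^0(X_{K'},\omega^n)\big)=O(n^m),\tag{2.3.7}$$
with a constant independent of $K'$.

Let $\mathsf E$ be an exceptional prime divisor of the normalized blow-up of $X_K$ along $R\cap X_K$. Write its completed local ring as $\kappa[[t]]$, in such a way that the functions on $X_K$ are algebraic over $\kappa(t)$. The étale maps $\mathcal M_{K'}\to\mathcal M_K$ identify the formal neighbourhoods of $R$. So, after trivializing $\omega$, each $s\in H^0(\mathcal M^*_{K'},\omega^n)$ has an expansion $\sum s_jt^j$ with $s_j\in\kappa$. We bound the poles of the $s_j$.

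Let $w$ be a prime divisor on a normal projective model of $\kappa$. By Eisenstein's theorem, the arc $\mathrm{Spec}\,\kappa[[t]]\to\mathcal M_K$ converges $w$-adically on an open disc of some radius $\rho_w>0$. For almost all $w$ we can take $\rho_w=1$, and the disc maps into one residue polydisc of $\mathcal M_K$. For the remaining $w$, shrink the disc so that it maps into one residue polydisc of a smooth toroidal compactification.

Near the boundary, the covers $\mathcal M_{K'}$ are dominated by Kummer covers of degree prime to $p$ [FC, Ch. IV]. A unit on an open disc has roots of every order prime to $p$. So all these covers split geometrically over all our discs. Moreover $s$ has norm at most $1$ for the model metric on $\omega$, because $\mathcal M_{K'}^*$ is proper over $\mathbb F$. Cauchy's inequality gives
$$|s_j|_w\le C_w^{\,n}\rho_w^{-j},$$
with $C_w$ independent of $K'$ and equal to $1$ for almost all $w$.

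Thus $s_j$ has poles bounded by $n+j$ times a fixed divisor. It lies in a space of dimension $O((n+j)^{m-1})$ independent of $K'$. So for any fixed $c'$, it takes $O(n^m)$ linear conditions to make $s$ vanish to order $>c'n$ along every $\mathsf E$. For $c'$ large, $s$ then lies near $R$ in the integral closure of the $(cn+1)$-st power of the ideal of $R\cap X_K$. By $(*)$ it vanishes on $X_{K'}$. This proves (2.3.7).

By (2.3.7), the $m$-dimensional part of $X_{K'}$ has bounded degree. So $\varprojlim X_{K'}$ has finitely many $m$-dimensional components, and each is finite over $\mathcal M_K$. Add them to $R$ and discard translates as before. The closure of the remaining ones has dimension less than $m$. ∎

## 3. Proof of the main theorem

### 3.1. The family attached to a root

Let $F$ be admissible, and let $y\in M_F(\mathbb F)$ have a frame $T$, split by $E$. Fix a root $\alpha$ of $T$ in $L$. Choose a set $\Sigma$ of primes of $E$, one above each $p$-adic prime of $F$, such that
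$$a_{\mathfrak P}:=\langle\alpha,\nu_{\mathfrak P}\rangle\ge0\qquad(\mathfrak P\in\Sigma).$$
Each $a_{\mathfrak P}$ is a difference of two slopes, so it lies in $\frac1f\mathbb Z\cap[0,1]$. Assume they are not all zero.

**Proposition 3.1.1.** *Let $c_{\mathfrak P}\in\frac1f\mathbb Z\cap[0,a_{\mathfrak P}]$ for $\mathfrak P\in\Sigma$, and put $\nu'_{\mathfrak P}=\nu_{\mathfrak P}-c_{\mathfrak P}\alpha^\vee$.*

1. *There is a rational point $y'$ with frame $T$ and cocharacters $\nu'_{\mathfrak P}$, and a smooth connected curve mapping to $Y_y/\mathcal K$ through the images of $y$ and $y'$.*
2. *If every $c_{\mathfrak P}$ is $0$ or $a_{\mathfrak P}$, then $\widetilde Y_y$ contains a rational point with frame $T$ and cocharacters $\nu'_{\mathfrak P}$. Its realizations are geometrically isomorphic to those of $y$, compatibly with $\psi$, $\xi$ and $T$.*
3. *If $a_{\mathfrak P}=0$, then $\widetilde Y_y$ is stable under the image of $\mathrm{SL}_2(\mathcal O_P)$ under the homomorphism $\mathrm{SL}_2(P)\to\mathcal J_y$ attached to $\alpha$ and $\mathfrak P$.*

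**3.1.2.** Fix $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$. The embeddings $E\to\overline{\mathbb Q}$ inducing $\mathfrak P$ fall into $f$ packets, according to their effect on the residue field. Number the packets by $\mathbb Z/f$ so that Frobenius adds $1$.

For subsets $J_{\mathfrak P}\subset\mathbb Z/f$, let $\Phi(J)$ be the CM type whose members above $\mathfrak P\in\Sigma$ form the packets in $J_{\mathfrak P}$. By the Shimura–Taniyama formula, the reduction of an abelian variety of this type has slope $|J_{\mathfrak P}|/f$ at $\mathfrak P$.

Take $J_{\mathfrak P}=[0,fa_{\mathfrak P})$. Let $\widetilde B_1,\widetilde B_2$ be polarized abelian varieties with CM by $\mathcal O_E$, of types $\Phi(J)$ and $\Phi(\varnothing)$. Let $B=B_1\times B_2$ be the reduction of $\widetilde B=\widetilde B_1\times\widetilde B_2$.

The annihilator of $\xi_y$ in $\mathfrak{sp}(h(y))$ is a Lie algebra in $\mathrm{Mot}$. Its root spaces for $\pm\alpha$ generate a subalgebra $\mathfrak s$ of rank $3$ over $F$. We claim that the polarization of $\widetilde B$ can be chosen so that
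$$\mathfrak s\simeq\mathfrak{su}(h(B)).$$
Each side is the sum of $\mathrm{Lie}\,\mathrm U(1)$ and a motive of rank one over $E$, and its bracket is determined by the Killing form on the latter. The two rank one motives have weight $0$ and slopes $a_{\mathfrak P}$, so they are isomorphic. The two Killing forms then differ by an element of $F^\times$, which is totally positive by (M2). Rescaling the polarization of $\widetilde B_2$ proves the claim. After an isogeny the polarization is prime to $p$, since the primes above $p$ split in $E/F$.

Decomposing under $\mathfrak s$ gives
$$h(y)\otimes_FE\simeq\bigoplus_i\mathrm{Sym}^{k_i}_Eh(B)\otimes_EN_i,\tag{3.1.3}$$
where Frobenius acts on each $N_i$ by an element of $E$. All slopes on the left lie in $[0,1]$. So the slopes $n_{i,\mathfrak P}\in\frac1f\mathbb Z$ of $N_i$ satisfy
$$0\le n_{i,\mathfrak P}\le1-k_ia_{\mathfrak P}.\tag{3.1.4}$$
By 2.1.1 we may take $N_i=h(B_3)\otimes_Eh(B_2)^{\otimes-k_i}$. Here $B_3$ is the reduction of any $\widetilde B_3$ of type $\Phi(J')$ with $|J'_{\mathfrak P}|=fn_{i,\mathfrak P}$.

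**3.1.5.** Let $W=H_1(\widetilde B,\mathbb Q)$, a skew-hermitian plane over $E$. Let $\mathscr X$ be the closure, in the PEL moduli scheme, of the connected Shimura variety for $\mathrm{SU}(W)$ through $\widetilde B$. Write $X$ for its geometric special fibre, $\mathcal B$ for the universal abelian scheme, and $b_0\in X$ for the point given by $B$.

The variety $X$ is normal by [PR03], as $p$ is of EL type here. It is also connected. If $\mathscr X$ is proper, this is Zariski's theorem. Otherwise $W$ is indefinite at all real places, $\dim X=[F:\mathbb Q]\ge2$, and the minimal compactification adds finitely many cusps to each fibre. Removing them preserves connectedness, by Grothendieck's local connectedness theorem. So $X$ is irreducible.

Let $X_\infty$ be the limit over all levels prime to $p$, and over all levels at the $\mathfrak P\in\Sigma$ with $a_{\mathfrak P}=0$, where $\mathcal B[\mathfrak P^\infty]$ is étale. By strong approximation $\mathrm{SU}(W)(\mathbb A^p_F)$ acts on $X_\infty$.

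The Hodge structure $\det_EW$ is constant on the Shimura variety. By (M3) we get isomorphisms
$$\det{}_Eh(\mathcal B_b)\simeq\det{}_Eh(B)\qquad(b\in X(\mathbb F)).$$
They are compatible with the level structures. By (M4) they are realized by an isomorphism of $F$-isocrystals over $X^{\rm perf}$.

Let $U\subset X$ be the open set where every $\mathcal B[\mathfrak P^\infty]$, $\mathfrak P\in\Sigma$, has a nonzero étale quotient. If $a_{\mathfrak P}>0$, then over $U^{\rm perf}$ this group is the product of a connected and an étale group, both of rank one over $\mathcal O_P$.

Let $\mathcal I\to U_\infty^{\rm perf}$ classify the isomorphisms $B[\mathfrak P^\infty]\simeq\mathcal B[\mathfrak P^\infty]$, for these $\mathfrak P$, that respect determinants. It is a torsor under $\prod_{a_{\mathfrak P}>0}\mathcal O_P^\times$. Indeed, the valuation of the determinant of an isomorphism is locally constant on $U$ and is zero at $b_0$. We write $b_0$ also for the base point of $\mathcal I$.

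**Lemma 3.1.6.** *The $\mathrm{SU}(W)(\mathbb A_F^p)$-orbit of $b_0$ is dense in $\mathcal I$.*

*Proof.* Let $Z$ be the closure of the orbit in $X$, at any finite level. By homogeneity $Z$ is smooth at $b_0$.

Extensions of $B_2[\mathfrak P^\infty]$ by $B_1[\mathfrak P^\infty]$ are classified by the formal group $B_1[\mathfrak P^\infty]$, and they lift to characteristic $0$. Comparing dimensions gives
$$\widehat X_{b_0}=\prod_{a_{\mathfrak P}>0}B_1[\mathfrak P^\infty].$$
Let $u\in E$ satisfy $u\bar u=1$ and be $p$-adically close to $1$. The self-isogeny $(u,u^{-1})$ of $B$ acts on this product by $u^2$, and preserves $\widehat Z_{b_0}$. By weak approximation, $\widehat Z_{b_0}$ is stable under an open subgroup of $\prod\mathcal O_P^\times$.

Chai's rigidity theorem [Ch08] says that a reduced irreducible formal subscheme of a $p$-divisible formal group is a $p$-divisible subgroup, if it is stable under an open subgroup of a connected reductive group acting without trivial subquotient. Therefore $\widehat Z_{b_0}$ is the product of some of the factors.

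Suppose the factor $\mathfrak P$ is missing. Then the connected–étale sequence of $\mathcal B[\mathfrak P^\infty]$ splits over $\widehat{\mathcal O}_{Z,b_0}$. At each finite level its splittings form a radicial scheme, and the fraction field of $\widehat{\mathcal O}_{Z,b_0}$ is separable over that of $\mathcal O_{Z,b_0}$. So the sequence splits at the generic point of the component through $b_0$.

Homomorphisms of $p$-divisible groups extend over discrete valuation rings [dJ, Corollary 1.2]. So $\mathcal B[\mathfrak P^\infty]$ has a nonzero étale summand at every point of $Z$. But Lemma 2.3.3, for $\mathrm{SU}(W)$, gives a point of $Z$ with finite orbit. By the argument of 2.3.1 its Frobenius commutes with $\mathrm{SU}(W)$, and so lies in $E$. At that point $\mathcal B[\mathfrak P^\infty]$ is isoclinic of slope $a_{\mathfrak P}/2>0$, a contradiction.

Hence $Z=X$ at every level, and the closure of the orbit in $\mathcal I$ surjects onto $U_\infty$. The self-isogenies $(u,u^{-1})$, with $u$ any unit at $p$ of norm $1$, show that this closure is stable under $\prod\mathcal O_P^\times$. So it is $\mathcal I$. ∎

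**3.1.7.** The isomorphism of 3.1.2 integrates to an action of the group scheme $\mathrm{SU}(h(B))$ in $\mathrm{Mot}$ on $(h(y),\psi_y,\xi_y)$. For $b\in X(\mathbb F)$, the motive $h(\mathcal B_b)$, with its hermitian form and determinant, defines a torsor under this group. Twisting by the torsor gives a triple $(h_b,\psi_b,\xi_b)$ with
$$h_b\otimes_FE=\bigoplus_i\mathrm{Sym}^{k_i}_Eh(\mathcal B_b)\otimes_EN_i.$$
The same twisting defines an adelic sheaf on $X$ and an $F$-isocrystal on $X^{\rm perf}$, whose fibres are the realizations of the $h_b$.

**Lemma 3.1.8.** *There is a proper surjection $X'\to X$, with $X'$ normal and irreducible, and a polarized abelian scheme $\mathcal A'\to X'$ with $F$-action up to isogeny, whose fibre at any point above $b$ has motive $(h_b,\psi_b)$. These identifications are realized by isomorphisms of adelic sheaves on $X'$ and of $F$-isocrystals on $X'^{\rm perf}$.*

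*Proof.* Take one summand of (3.1.3), with $k=k_i\ge1$. Then $k$ divides $f$. By (3.1.4), the sets $J_{\mathfrak P}+jf/k$ for $0\le j<k$ are disjoint, and $J'_{\mathfrak P}$ can be chosen disjoint from all of them.

Let $\sigma$ be an automorphism of $\overline{\mathbb Q}_p$ lifting Frobenius. Let $\mathscr X_j$ be the conjugate of $\mathscr X$ by $\sigma^{jf/k}$, and $\mathbb W_j$ the variation of Hodge structure of its universal abelian scheme. On the generic fibre of $\mathscr P=\prod_j\mathscr X_j$ consider
$$\mathbb W=\mathbb W_0\otimes_E\cdots\otimes_E\mathbb W_{k-1}\otimes_EH_1(\widetilde B_3)\otimes_EH_1(\widetilde B_2)^{\otimes-k}.$$
At an embedding above $\Sigma$, the last factor has type $(0,k)$. By disjointness, all but at most one of the other $k+1$ factors have type $(0,-1)$. Hence $\mathbb W$ is polarizable of type $\{(-1,0),(0,-1)\}$.

At small enough level, $\mathbb W$ therefore defines a morphism of Shimura varieties to a Siegel variety. Hodge classes on abelian varieties are absolute [De82]. So, over a finite extension of the base field, the Tate modules of the resulting abelian scheme are the corresponding tensor products. Away from $p$ they are unramified on $\mathscr P$.

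Let $\mathscr P'$ be the normalized closure of the graph of this morphism in the product of $\mathscr P$ with the Siegel moduli scheme. By the Néron–Ogg–Shafarevich criterion, $\mathscr P'$ is proper over $\mathscr P$. By (M3) and (M4), the abelian scheme on its special fibre has the tensor products above as its motives, adelic sheaf and $F$-isocrystal.

Iterated relative Frobenius maps $X$ to the special fibre of $\mathscr X_j$, and pulls the universal family back to one that is $E$-linearly isogenous to $\mathcal B$. Pull $\mathscr P'$ back along the resulting map $X\to\mathscr P$. We obtain a proper cover of $X$ with an abelian scheme realizing $h(\mathcal B_b)^{\otimes k}\otimes N_i$.

Choose $X'$ dominating these covers for all $i$. The summands with $k_i=0$ are realized by constant abelian schemes. The symmetrizing projectors, the conjugation of $h_b\otimes_FE$ and the form $\psi_b$ are algebraic on closed fibres and invariant under monodromy. By (M5) they extend over $X'$, and they cut out $\mathcal A'$. The form is a polarization above $b_0$, hence everywhere. ∎

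*Proof of Proposition 3.1.1.* A point $b\in\mathcal I(\mathbb F)$ trivializes the adelic and crystalline realizations of the torsor in 3.1.7. So $(h_b,\psi_b,\xi_b)$ defines a rational point $\Psi(b)\in\mathrm{Ig}_y(\mathbb F)$, and $\Psi(b_0)=y$. The map $\Psi$ is equivariant for $\mathrm{SU}(W)(\mathbb A_F^p)\to\mathcal L_F$. At primes with $a_{\mathfrak P}=0$ it is also equivariant for $\mathrm{SL}_2(\mathcal O_P)\to\mathcal J_y$.

By Lemma 3.1.8 and Dieudonné theory over perfect rings [Lau], $\Psi$ is induced by a morphism
$$\mathcal I'=\mathcal I\times_{X^{\rm perf}}X'^{\rm perf}\longrightarrow\mathrm{Ig}_y.$$
The preimage of $\widetilde Y_y$ has closed image in $\mathcal I$, and this image contains the orbit of $b_0$. Lemma 3.1.6 gives $\Psi(\mathcal I(\mathbb F))\subset\widetilde Y_y$. This proves (3).

By weak approximation, $W$ has an orthogonal decomposition into two lines with any prescribed signs at its indefinite places. So the connected Shimura variety contains a CM point isogenous to a product of abelian varieties of types $\Phi([fc_{\mathfrak P},fa_{\mathfrak P}))$ and $\Phi([0,fc_{\mathfrak P}))$. Let $b'\in X_\infty(\mathbb F)$ be its reduction.

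The torsor defined by $b'$ reduces to the diagonal torus of $\mathrm{SU}(h(B))$, which maps to $T$ by $\alpha^\vee$. So $T$ acts on $(h_{b'},\psi_{b'},\xi_{b'})$. The slopes $(a_{\mathfrak P},0)$ have become $(a_{\mathfrak P}-c_{\mathfrak P},c_{\mathfrak P})$, so the new cocharacters are the $\nu'_{\mathfrak P}$. Under the hypothesis of (2), $b'$ lies in $U_\infty$. The image under $\Psi$ of any lift of $b'$ to $\mathcal I$ proves (2).

For (1), the map $\mathcal I'\to Y_y/\mathcal K$ factors through the perfection of a finite étale cover of the preimage of $U$ in $X'$. Take a component of this cover containing a point above the base point of $\mathcal I$, and normalize $X'$ in it. Choose a smooth connected curve mapping to this normalization, through that point and a point above $b'$.

After a purely inseparable cover, an open part of the curve maps to $Y_y/\mathcal K$. The abelian scheme on this open part is $p$-isogenous to $\mathcal A'$, so it has good reduction and the map extends to the whole curve. Its value above $b'$ is a rational point with triple $(h_{b'},\psi_{b'},\xi_{b'})$. ∎

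### 3.2. The closure of one Hecke orbit

**Proposition 3.2.1.** *If $y$ has a frame, then $Y_y$ is small and contains a central point with a frame.*

*Proof.* Use a Weyl-invariant norm, and induct on $\sum_{\mathfrak P}\|f\nu_{\mathfrak P}^{\rm der}\|^2$.

If this sum is zero, then $y$ is central and $\mathcal L_F=I_y(\mathbb A_F^p)$. By finiteness of the class number of $I_y$, the orbit of $y$ is finite modulo $\mathcal K$.

Otherwise some $f\nu^{\rm der}_{\mathfrak P}$ is a nonzero element of the coroot lattice, and so is not minuscule. Choose a root $\alpha$ with $\langle\alpha,f\nu_{\mathfrak P}\rangle\ge2$. Subtracting $\alpha^\vee$ strictly decreases the norm of $f\nu^{\rm der}_{\mathfrak P}$. Apply Proposition 3.1.1(1) with $c_{\mathfrak P}=1/f$ at this prime and $0$ at the others. By induction $Y_{y'}\subset Y_y$ is small and contains a central point with a frame. The translates of the curve cover the orbit of $y$, so $Y_y$ is small by Lemma 2.3.6. ∎

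For a rational point $x$ of $\mathrm{Ig}_{x_0}$, write $Y_{x,F}\subset M_F$ for the closure of the orbit of $x_F$.

**Corollary 3.2.2.** *For every admissible $F$, the set $Y_{x,F}$ is small and has central points. Every central point $z$ of it is rational, and $I_z$ is split at the primes above $p$.*

*Proof.* Choose $F'\supset F$ over which $x$ has a frame. Smallness follows from Proposition 3.2.1 and 2.1.5, and central points exist by Lemma 2.3.3.

By Lemma 2.3.4, $z_{F'}$ is linked to a point with a frame. So it is rational, and its group is split above $p$. The tensor $\xi_{z_{F'}}$ has coefficients in $F$, because its $\ell$-adic realization does. ∎

### 3.3. Comparing two Hecke orbits

**Lemma 3.3.1.** *If $y$ has a frame, then $\widetilde Y_y$ is stable under $\mathcal J_y$.*

*Proof.* The $j\in\mathcal J_y$ with $yj\in\widetilde Y_y$ are those with $\widetilde Y_yj\subset\widetilde Y_y$, and they form a closed submonoid. It contains $I_y(F)$, since a self-isogeny acts on $y$ at $p$ as its inverse does away from $p$. By weak approximation for $T\simeq\mathrm U(1)^{\dim T}$, it contains $T(F\otimes\mathbb Q_p)$.

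The factor of $\mathcal J_y$ at a prime of $F$ is the group of $P$-points of a split reductive group. This group has maximal torus $T$, and its roots are the $\alpha$ with $\langle\alpha,\nu_{\mathfrak P}\rangle=0$. It is generated by $T(P)$ and the images of $\mathrm{SL}_2(\mathcal O_P)$ for these roots.

If $\alpha$ vanishes on every $\nu_{\mathfrak P'}$, it is a root of $I_y$, and we use weak approximation for the corresponding form of $\mathrm{SL}_2$. Otherwise we use Proposition 3.1.1(3). ∎

**Proposition 3.3.2.** *For any two rational points $x,x'$ of $\mathrm{Ig}_{x_0}$, there is an admissible $F$ with $Y_{x',F}\subset Y_{x,F}$.*

*Proof.* Choose frames $T,T'$ over a common $E/F$. Consider the geometric isomorphisms of realizations that respect $\psi$ and $\xi$ and carry $T$ to $T'$. Since $L$ is connected, they induce a single Weyl orbit of isomorphisms $T\simeq T'$, independent of the realization. Fix one.

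The crystalline realizations of $x$ and $x'$ are isomorphic. So for each $\mathfrak P$, their cocharacters at $\mathfrak P$ are Weyl conjugate. Proposition 3.1.1(2) lets us apply any reflection at one pair $\{\mathfrak P,\overline{\mathfrak P}\}$ and leave the others unchanged. After finitely many steps we reach a rational point $y\in\widetilde Y_{x_F}$ with the same cocharacters as $x'_F$, hence the same normalized Frobenius in $T(F)$.

By (M1), the $T$-equivariant isogenies $y\to x'_F$ form a $T$-torsor. At a real place its class is represented by an element $t\in T(\mathbb R)$ with $t^2=1$, and twisting by it replaces $\psi$ by $\psi(\cdot,t\,\cdot)$. Both forms are polarizations, so $t=1$.

The torsor is thus a product of conics $u\bar u=d_i$, with $d_i\in F$ totally positive. Multiplying by norms from $E$, we make the $d_i$ $p$-adically close to $1$. Then $F'=F(\sqrt{d_1},\sqrt{d_2},\dots)$ is admissible, and $y_{F'}$ is isogenous to $x'_{F'}$. So these two points lie in one orbit of $\mathcal J_{x_{F'}}\times\mathcal L_{F'}$. By Lemma 3.3.1, $x'_{F'}\in\widetilde Y_{x_{F'}}$. ∎

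The field in Proposition 3.3.2 depends on the two points. The next result removes this dependence.

**Proposition 3.3.3.** *Let $x,x'$ be rational points of $\mathrm{Ig}_{x_0}$. If $Y_{x,F_0}$ and $Y_{x',F_0}$ contain isogenous central points $z$ and $z'$, then $Y_{x',F_0}\subset Y_{x,F_0}$.*

*Proof.* Let $\mathrm{RZ}$ be the formal scheme over $\mathbb F$ of polarized $p$-divisible groups with $\mathcal O_P$-action and a compatible quasi-isogeny from $A_z[p^\infty]$. It is locally formally of finite type, and there is a uniformization map $\Theta_0:\mathrm{RZ}\to M_{F_0}$ [RZ]. By Serre–Tate, $\Theta_0$ induces isomorphisms on completed local rings. Put
$$\mathcal G=\Theta_0^{-1}(Y_{x,F_0}).$$
This closed formal subscheme is stable under $I_z(F_0)$. That group is dense in $I_z(P)$, because $I_z$ splits over $P$ [Sa, §3]. By continuity $\mathcal G$ is stable under $I_z(P)$.

Take $F$ as in Proposition 3.3.2, and put $d=[F:F_0]$ and $Y=Y_{x,F}$. As $F$ is split over $F_0$ at $p$, the uniformization map at $z_F$ is $\Theta:\mathrm{RZ}^d\to M_F$. The subscheme $\mathcal G^d$ is stable under $I_z(F)$.

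Call a formal branch of $Y$ at a closed point *good* if some $\mathcal L_F$-translate of it lifts through $\Theta$ to $\mathcal G^d$. Two lifts of translates of one branch differ by an element of $I_z(F)$. So every lift of every translate of a good branch lies in $\mathcal G^d$.

*Step 1: some branch at $z_F$ is good.* This is clear if $Y_{x,F_0}$ has dimension $0$. Otherwise choose a smooth connected curve $\Gamma\to Y_{x,F_0}/\mathcal K$ meeting the orbit of $x_{F_0}$, with marked point mapping to $z$. Its translates under $\mathcal L_F$ are dense in $Y/\mathcal K$.

The orbit of $z_F$ is finite modulo $\mathcal K$, as $z_F$ is rational and central. The stabilizer of $z_F$ in $\mathcal L_F$ comes from $I_z(F)$, so it preserves the germ of $\mathcal G^d$ at the base point. Hence this germ can be transported to each point of the orbit. The resulting germs contain the germs of all translates of $\Gamma$ at their marked points.

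Let $m=\dim Y$. If no branch at $z_F$ were good, these finitely many germs would meet $Y$ in dimension less than $m$. Then $O(n^{m-1})$ conditions would make a section of $\omega^n$ vanish to order $>cn$ at all marked points. By $(*)$ it would vanish on $Y$. This contradicts the ampleness of $\omega$.

*Step 2: every branch at a central point is good.* Branches correspond to closed points of the normalization $Y^{\rm n}$ of $Y$. By Lemma 2.3.4 it suffices to show that linking preserves goodness. This is clear for $\mathcal L_F$-translation.

Let $Z'\to Y^{\rm n}$ be a connected variety over which the abelian scheme is isogenous to a constant one, and suppose it passes through a good point. After a translation, $Z'$ maps to the locally noetherian formal scheme
$$\mathrm{RZ}^d\times_{M_F}Y^{\rm n}.$$
The completed local rings of this formal scheme are those of $Y^{\rm n}$, so they are domains. Therefore the locus where the ideal of $\mathcal G^d$ is zero is open and closed. It contains the image of $Z'$.

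*Step 3: descent.* After a translation, $z'=\Theta_0(u)$ for some $u\in\mathrm{RZ}(\mathbb F)$. Lift a formal branch of $Y_{x',F_0}$ at $z'$ to $\mathrm{RZ}$. Its diagonal image in $\mathrm{RZ}^d$ lies in the lift of a branch of $Y$ at the central point $z'_F$. By Step 2 it lies in $\mathcal G^d$. So the branch itself lies in $\mathcal G$.

Thus $Y_{x,F_0}$ contains a component of $Y_{x',F_0}$, and by transitivity it contains all of $Y_{x',F_0}$. ∎

*Proof of Theorem 1.1.3.* For each rational point $x$ of $\mathrm{Ig}_{x_0}$ choose a central point $z_x\in Y_{x,F_0}$, and put $z=z_{x_0}$. By Proposition 3.3.2 and Lemma 2.3.4, $z$ and $z_x$ become isogenous over an admissible field. So the isogenies $z\to z_x$ form an $I_z$-torsor over $F_0$, trivial at the real places and at $p$. The level structures trivialize it at all other places, since both points are central.

The Tate–Shafarevich set of the linear algebraic group $I_z$ is finite. So the $z_x$ fall into finitely many isogeny classes. By Proposition 3.3.3 there are only finitely many sets $Y_{x,F_0}$. Their union is small. By 2.1.5 so is its preimage in $M_{\mathbb Q}$, which contains $\mathscr S_L$. ∎

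### 3.4. Finishing the proof

Let $\mathcal T$ be the set of triples $x=(A,\psi,\xi)$, where $(A,\psi)$ is principally polarized of dimension $g$ and $\xi$ is an integral algebraic class of codimension $r$ with $Q(\xi,\xi)\le N$. By antisymmetrization, view $\xi$ as a morphism $\mathbb Q(r)\to h(A)^{\otimes2r}$. This multiplies $Q$ by a constant.

**Lemma 3.4.1.** *The realizations of the classes $\xi$ lie in finitely many geometric $\mathrm{Sp}_{2g}$-orbits. These orbits are closed, defined over $\mathbb Q$, and independent of the realization.*

*Proof.* Let $G$ be the $\mathbb Q$-group of self-isogenies of $(A,\psi)$. It is anisotropic, so the orbit of the rational vector $\xi$ under $G$ is closed [Ke]. Over $\mathbb Q_\ell$, $G$ is the centralizer in $\mathrm{Sp}_{2g}$ of the torus generated by the normalized Frobenius, and this torus fixes $\xi$. By Luna's criterion [Lu], the $\mathrm{Sp}_{2g}$-orbit of $\xi$ is closed too.

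Closed orbits are separated by finitely many invariants. We may take these to be complete contractions of powers $\xi^{\otimes e}$ with $\psi$. Their values are rational numbers independent of the realization. Their denominators are bounded by integrality. Their absolute values are bounded by (M2) and the Cauchy–Schwarz inequality. ∎

**Lemma 3.4.2.** *The set $\mathcal T$ is a finite union of subsets with the following property. There are a supersingular motive $C$, a morphism $\epsilon:\mathbb Q(r)\to C$ and an integer $e$ such that:*

1. *each member has a morphism $\xi^+:C\to h(A)^\otimes$ with $\xi=\xi^+\epsilon$, making $(A,\psi,\xi^+)$ a datum;*
2. *for any two members there are isomorphisms of their $\ell$-adic Tate modules for all $\ell\ne p$, and a quasi-isogeny $\phi$ of their $p$-divisible groups with $p^e\phi^{\pm1}$ integral, all respecting $\psi$ and $\xi^+$.*

*Proof.* By Lemma 3.4.1 we may fix the closed orbit $O$. Its stabilizers are reductive. Let $C_x\subset h(A)^\otimes$ be the submotive killed by the Lie algebra of the stabilizer of $\xi$. It is supersingular. If the integer $n$ of 2.1.1 is large, the pointwise stabilizer of $C_x$ is the identity component of the stabilizer of $\xi$.

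For two members $x,x'$, their isomorphisms form an affine scheme in $\mathrm{Mot}$. It maps to the motive of weight-preserving maps $C_x\to C_{x'}$. That motive is trivial by (M1), so the image is a finite $\mathbb Q$-scheme $\Pi(x,x')$. It is a torsor under $\Pi(x,x)$. In each realization it is the scheme of connected components of the transporter from $\xi$ to $\xi'$.

Spread out $O$, and the transporter over $O\times O$, away from a finite set of primes containing $p$. We can arrange that the transporter is smooth, with geometrically connected fibres over a finite étale cover of $O\times O$. Then all $\Pi(x,x')$ are unramified outside this set.

By Hermite's theorem, after a finite partition all these torsors are trivial. Fix one member $x_1$, put $C=C_{x_1}$, and choose a rational point of each $\Pi(x_1,x)$. This gives (1). Outside the finite set of primes, Lang's theorem and Hensel's lemma give (2).

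At each remaining $\ell\ne p$, the integral points of $O$ form a compact set, in which the orbits of $\mathrm{Sp}_{2g}(\mathbb Z_\ell)$ are open. So there are finitely many orbits.

At $p$, fix the Newton polygon. By Manin's theorem [Man], all our $p$-divisible groups have isogenies of bounded degree to a fixed one, with isocrystal $\mathbb D$. Transport $(\psi,\psi^{-1},\xi)$ to $\mathbb D$. We obtain a bounded set in a finite-dimensional $\mathbb Q_p$-space of Frobenius-invariant tensors, contained in one closed $\mathrm{GL}_{2g}$-orbit.

The fixed locus of the slope torus in this orbit is smooth, and the orbits of the centralizer of the torus are open in it, as one sees on tangent spaces. So a compact open subgroup of $\mathrm{Aut}(\mathbb D)$ has open orbits on the Frobenius-invariant points. By compactness, finitely many of these orbits contain all our tensors.

After a further finite partition, we thus have maps as in (2) from a fixed member to all others, respecting $\psi$ and $\xi$. At each of the finitely many exceptional primes, such a map changes $\xi^+$ by an element of a fixed finite group of automorphisms of the realization of $C$. Partition once more according to these elements. The composite maps between two members of one part then respect $\xi^+$. ∎

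*Proof of Theorem 1.1.1.* We may assume $\mathcal A$ has constant dimension $g$. It suffices to treat the pairs $(s,\xi)$ in one subset of Lemma 3.4.2. Take one of its members as the datum $x_0$.

Every other member $(A,\psi,\xi)$ defines a rational point of $\mathrm{Ig}_{x_0}$, hence a point of $\mathscr S_L$. The abelian variety $A^\flat$ at this point has a quasi-isogeny $\phi:A^\flat\to A$ that preserves polarizations, with $p^e\phi^{\pm1}$ integral.

Take $K$ preserving the integral Tate module of $A_0$. By Theorem 1.1.3, $Y=\mathscr S_L/\mathcal K$ is finite over $\mathcal M_K$. The level structure carries $\xi_0\epsilon$ to a section $\xi_Y$ of the integral cohomology sheaf on $Y$, and $\phi$ carries its value at $A^\flat$ to $\xi$.

Let $H\to Y\times S$ be the scheme of quasi-isogenies that preserve polarizations and satisfy the same bound. It is proper over $S$. Indeed, the abelian varieties related to the fibres of $\mathcal A$ in this way are parametrized by a projective $S$-scheme, and $Y$ is finite over $\mathcal M_K$. On $H$ the section $\xi_Y$ gives a section of $R^{2r}a_*\widehat{\mathbb Z}^p(r)$, which takes all our classes as values.

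Let $H_j$ be the normalization of an irreducible component of $H$, and $S_j$ the normalization of its closed image in $S$. The map $\pi_1(H_j)\to\pi_1(S_j)$ has open image. So $H_j\to S_j$ factors through a connected finite étale cover $Z_j\to S_j$ to which the section descends. These $Z_j$, with the descended sections, have the required property. ∎
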